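\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{context}[thm]{Context}
\newtheorem{ex}[thm]{Example}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Mat}{Mat}
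\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}

\begin{document}
\title{The factorization of nonnegative trigonometric polynomials in two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fej\'er--Riesz theorem writes a nonnegative trigonometric polynomial in one variable as the squared modulus of a polynomial. In two variables, a nonnegative trigonometric polynomial is known to be a sum of such hermitian squares, but the published bounds on the number of terms grow with the degree. We prove that two hermitian squares always suffice. More generally, a positive semidefinite matrix of rank $r$ over the Laurent polynomials in two variables equals $A^*A$ for a Laurent polynomial matrix $A$ with $r+1$ rows, and we determine exactly when $r$ rows are enough. As an application, we solve the unitary extension problem in two variables. It follows that every compactly supported orthonormal scaling function on the plane has compactly supported orthonormal wavelets. The results hold with real as well as complex coefficients. The proof starts from a factorization with denominators in one variable, and cancels them using a strong approximation property of unitary polynomial loops.
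\end{abstract}

\maketitle

\setcounter{secnumdepth}{2}
\setcounter{tocdepth}{2}

\tableofcontents

\section{Introduction}

In 1916, Fej\'er and Riesz showed that a trigonometric polynomial which is nonnegative on the unit circle $\bT$ has the form $|a|^2$ for a polynomial $a$ \cite{Fej16}. This theorem and its matrix version \cite{Ros68} are the basis of spectral factorization, and they are used throughout harmonic analysis, prediction theory, control theory and filter design. The problem of finding the correct statement in two variables goes back at least to Calder\'on and Pepinsky \cite{CP52} and Rudin \cite{Rud63}.

We describe the problem first with complex coefficients. The general form of our results, which covers real coefficients and singular matrices, is given in Section \ref{subsection: full generality}. Let $R=\bC[z^{\pm1},w^{\pm1}]$, with the involution $f\mapsto f^*$ given by complex conjugation of functions on the torus $\bT^2$. A \emph{hermitian square} is an element $|a|^2=a^*a$. Two features of the one-variable theorem are lost at once.

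\begin{ex}[More terms, and higher degree]\label{E:basic}
The function $f=5+z+z^{-1}+w+w^{-1}$ is positive on $\bT^2$. It is irreducible in $R$, because $zwf$ is a primitive quadratic polynomial in $w$ whose discriminant $(z^2+3z+1)(z^2+7z+1)$ is not a square. So $f$ is not a hermitian square.

Next, let $x=i\frac{1-z}{1+z}$ and $y=i\frac{1-w}{1+w}$, which are real on $\bT^2$, and consider
\[
g=|1+z|^4\,|1+w|^4\,(x^4y^2+x^2y^4-3x^2y^2+1).
\]
This is a nonnegative trigonometric polynomial of degree $2$ in each variable. The last factor is Motzkin's polynomial, which is not a sum of squares in $\bR[x,y]$. Hence $g$ is not a sum of hermitian squares of polynomials of degree at most $2$ in each variable, however many terms one allows.
\end{ex}

If both the number of terms and their degrees are left free, then a representation always exists. For strictly positive functions, in any number of variables, see \cite{Dri04}. For nonnegative functions on $\bT^2$ this is a theorem of Scheiderer \cite{Sch06}, and it is false on $\bT^d$ for $d\geq3$ \cite{Sch00}. The degrees of the terms cannot be bounded in terms of the degree of $f$ \cite{Sch05}. There remains the question of how many terms are needed. The best published bound that we know is Dritschel's \cite{Dri25}, which applies to matrices as well, and which is twice the degree of $f$ in one of the variables. In this paper we find the exact answer.

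\subsubsection{The factorization}

Our main result says that the smallest number compatible with Example \ref{E:basic} is the correct one.

\begin{thm}[cf.\ Theorem \ref{T:main}]\label{T:intro}
Every $f\in R$ that is nonnegative on $\bT^2$ can be written as
\[
f=|a|^2+|b|^2,\qquad a,b\in\bC[z,w].
\]
More generally, every $n\times n$ matrix $F$ over $R$ that is positive semidefinite on $\bT^2$ equals $A^*A$ for an $(n+1)\times n$ matrix $A$ over $\bC[z,w]$.
\end{thm}

Nothing is assumed about the zeros of $f$ or of $\det F$ on the torus. The number $n+1$ is optimal for every $n$. Our argument does not use the theorems of Scheiderer and Dritschel, so it also gives a new proof that a representation exists.

We deduce Theorem \ref{T:intro} by applying a result on square factorizations to the block matrix $F\oplus(\det F)$: a positive semidefinite matrix with determinant $q^*q\neq0$ equals $A^*A$ for a square matrix $A$ with $\det A=q$. This has two ingredients:
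\begin{enumerate}
\item the case where $q$ is a unit (Theorem \ref{T:unimodular});
\item a procedure that splits off one prime factor of $q$ at a time (Proposition \ref{P:split_prime}).
\end{enumerate}
The main new step is the cancellation of poles in the proof of (1).

\subsection{Unitary extension and wavelets}

Suppose that $v\in R^n$ satisfies $v^*v=1$. The \emph{unitary extension problem} asks whether $v$ is the first column of a matrix $U$ over $R$ with $U^*U=1$. It is a hermitian analogue of Serre's problem on unimodular rows, and it is the step that leads from a compactly supported scaling function to compactly supported orthonormal wavelets. The answer is positive in one variable \cite{LLS96}. To our knowledge it has been open in two or more variables; see \cite{KPS16} for a discussion.

\begin{thm}[Corollary \ref{C:extension} + Corollary \ref{C:wavelets}]\label{T:intro_extension}
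Every $n\times l$ matrix $V$ over $R$ with $V^*V=1$ consists of the first $l$ columns of an $n\times n$ matrix $U$ over $R$ with $U^*U=1$. Consequently, for any dilation matrix, a multiresolution analysis of $L^2(\bR^2)$ with a compactly supported orthonormal scaling function has compactly supported orthonormal wavelets.
\end{thm}

We also obtain tight wavelet frames with the optimal number of generators (Corollary \ref{C:frames}), and we show that the ring of real trigonometric polynomials in two variables has Pythagoras number exactly $4$ (Corollary \ref{C:pythagoras}).

\vspace{10pt}
We now outline the two ingredients.

\subsection{Cancelling poles via strong approximation}

Let $H\in\SL_n(R)$ be positive definite on $\bT^2$, and let $K=\bC(z)$. We construct $A\in\SL_n(R)$ with $H=A^*A$ in three stages.

\subsubsection*{Stage 1} The matrix $H$ is the transition function of a vector bundle on the projective $w$-line over $K$. Positivity forces this bundle to be semistable, and hence trivial. This gives a factorization $H=G^*G$ with $G\in\SL_n(K[w^{\pm1}])$. The coefficients of $G$ may have poles in $z$, and we are free to replace $G$ with $UG$ for any unitary matrix $U$ over $K[w^{\pm1}]$.

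\subsubsection*{Stage 2} A unitary Laurent polynomial matrix in $z$ is bounded on the circle, but a pole at the origin gives it a great deal of freedom inside the disc. We show that it can be chosen to agree with any elementary matrix, to any finite order, at finitely many given points of the punctured disc. This is a form of strong approximation for the anisotropic group $\SU_2$. The inverse function theorem proves it for elementary matrices near the identity, and the rest follows by taking products.

\subsubsection*{Stage 3} The Euclidean algorithm writes $G^{-1}$ as a product of elementary matrices whose entries are monomials in $w$. After conjugation by a unitary diagonal matrix, each factor is independent of $w$ and has no poles in the punctured disc. Stage 2 therefore replaces each factor with a unitary matrix that is close to it at the poles. For the product $U$ of these matrices, $UG$ has no poles in the punctured disc. The identity $(UG)^*(UG)=H$ then rules out poles on and outside the circle.

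\subsection{Splitting off factors of the determinant}

A positive semidefinite matrix $H$ is a hermitian form on $R^n$, and a factorization $H=T^*H'T$ amounts to an enlargement of $R^n$ to a free module on which the form is still integral. Since reflexive $R$-modules are free, one only has to find the enlargement at the generic point of a component of the curve $\det H=0$. What is needed there is an isotropic vector for a form over the function field of the component. Positivity of $H$ removes the obstructions coming from orderings of that field, and by a theorem of Witt there are no others.

\subsection{Full generality}\label{subsection: full generality}

We now let $k$ be either $\bR$ or $\bC$, and we take $R=k[z^{\pm1},w^{\pm1}]$. The case $k=\bR$ is the one that produces real filters and real wavelets.

\begin{thm}[Theorem \ref{T:square} + Theorem \ref{T:main}]
Let $F$ be an $n\times n$ matrix over $R$ that is positive semidefinite on $\bT^2$ and has rank $r\geq1$ over $k(z,w)$. Let $\delta$ be any nonzero principal $r\times r$ minor of $F$. The least number of rows of a matrix $A$ over $R$ with $F=A^*A$ is $r$ if $\delta=q^*q$ for some $q\in R$, and it is $r+1$ otherwise. If $r=n$ and $\det F=q^*q$, then one can take $A$ square with $\det A=q$.
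\end{thm}

All of our results concern two variables. We do not know whether Theorem \ref{T:intro_extension} holds in three or more.

\subsubsection{Related work}

\noindent\emph{Factorization in two variables.} Geronimo and Woerdeman \cite{GW04} characterized the positive trigonometric polynomials that equal $|a|^2$ for a single polynomial $a$ without zeros on the closed bidisc. We impose no condition on the zeros of the factors. Factorizations with denominators were studied by Kummert \cite{Kum90} and Basu \cite{Bas00}, and for the scalar case the bound of four real squares with denominators is contained in Pfister's theorem \cite{Pfi67}. Without positivity or an involution, the fact that a polynomial matrix in two variables factors along any factorization of its determinant appears in \cite{MLK77}.

\medskip

\noindent\emph{Quadratic forms over rings.} For real symmetric matrices over $\bR[t]$, the bound of $n+1$ rows is proved in \cite{BPSV19}, and the criterion for a square factorization in \cite{HS19}. Our theorems are false on the affine plane: sums of squares in $\bR[x,y]$ have unbounded length \cite{CDLR82}, and there are positive definite unimodular forms over $\bR[x,y]$ that are not constant \cite{Par78}. Further surfaces with infinite Pythagoras number are given in \cite{BK23}.

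\medskip

\noindent\emph{Methods.} Stage 1 is the standard argument for Harder's theorem on forms over a polynomial ring in one variable. Clearing denominators in one variable by lifting elementary matrices is the idea of Seshadri's theorem \cite{Ses58}; here the lifts have to be unitary. The use of strong approximation to compare integral forms goes back to Eichler and Kneser \cite{Kne66}. It is developed over affine curves in \cite{HLT23}, where it is applied to isotropic forms. The passage through reflexive modules in dimension two follows \cite{CTS79}.

\section{Preliminaries}

\subsection{Notation}

\noindent\textit{Rings.} Throughout, $k$ is $\bR$ or $\bC$. We set
\[
P=k[z^{\pm1}],\qquad K=k(z),\qquad R=k[z^{\pm1},w^{\pm1}],\qquad L=k(z,w).
\]
The ring $R$ is a regular unique factorization domain of dimension $2$. Its units are the monomials $cz^iw^j$ with $c\in k^\times$.

\medskip

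\noindent\textit{The involution.} We write $f\mapsto f^*$ for the involution of $L$ that conjugates the coefficients and sends $z,w$ to $z^{-1},w^{-1}$. Its fixed field is denoted by $L_0$. On $\bT^2=\{|z|=|w|=1\}$ we have $f^*=\overline f$. For a matrix $A=(a_{ij})$ we set $A^*=(a_{ji}^*)$. A square matrix $U$ is \emph{unitary} if $U^*U=1$. If $S\subset L$ is a subring stable under the involution, then $\SU_n(S)$ is the group of unitary matrices in $\SL_n(S)$.

\medskip

\noindent\textit{Positivity.} A square matrix $F$ over $L$ is \emph{positive semidefinite} if $F=F^*$ and the value of $F$ is positive semidefinite at every point of $\bT^2$ where it is defined. A nonzero element of $R$ vanishes on a nowhere dense subset of $\bT^2$. By continuity, it is therefore enough to check positivity away from the zeros of one such element.

\medskip

\noindent\textit{The punctured disc.} We let $\bD^\circ=\{z\in\bC : 0<|z|<1\}$, and we let $\cO\subset K$ be the ring of rational functions with no pole in $\bD^\circ$. Note that $P\subset\cO$. Suppose that $h\in k[z]$ has all of its complex roots in $\bD^\circ$. Then the zeros of $h^*$ lie in $\{|z|>1\}$, so $h^*$ is invertible both in $\cO$ and in $P/hP$. The denominator of an element of $\cO$ in lowest terms is prime to $h$, so $P/hP\to\cO/h\cO$ is surjective.

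\medskip

\noindent\textit{Elementary matrices.} For $i\neq j$, we write $e_{ij}(\xi)$ for the matrix obtained from the identity by putting $\xi$ in position $(i,j)$.

\subsection{Classical results}

We will use the following four theorems.

\begin{thm}[Fej\'er--Riesz \cite{Fej16}]\label{T:FR}
If $f\in P$ is nonnegative on $\bT$, then $f=a^*a$ for some $a\in k[z]$.
\end{thm}

\begin{thm}[Birkhoff--Grothendieck; see \cite{HM82}]\label{T:birkhoff}
Every $H\in\GL_n(K[w^{\pm1}])$ can be written as $H_-\diag(w^{d_1},\dots,w^{d_n})H_+$, with $H_-\in\GL_n(K[w^{-1}])$, $H_+\in\GL_n(K[w])$ and $d_i\in\bZ$.
\end{thm}

\begin{thm}[Seshadri, Swan \cite{Ses58,Swa78}]\label{T:free}
Every finitely generated projective $R$-module is free.
\end{thm}

Over a regular ring of dimension $2$, finitely generated reflexive modules are projective. So the dual of any finitely generated $R$-module is free. We will also use the following description of the double dual \cite[Ch.~VII, \S4]{Bou72}. If $N\subset L^n$ is a finitely generated $R$-submodule that spans $L^n$, then its double dual is $\bigcap_\fp N_\fp$, where $\fp$ runs over the primes of height one, and its localization at each such $\fp$ is $N_\fp$.

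\begin{thm}[Witt \cite{Wit37}]\label{T:witt}
Let $\kappa$ be a finitely generated field of transcendence degree $1$ over $\bR$. A nondegenerate quadratic form of dimension at least $3$ over $\kappa$ is isotropic if it is indefinite for every ordering of $\kappa$. The condition is empty if $\kappa$ has no orderings.
\end{thm}

\subsection{Orderings}

Let $S_0$ be a discrete valuation ring with uniformizer $t$, and fix an ordering of its residue field. For either choice of sign, the fraction field of $S_0$ has an ordering in which $t$ has that sign and every unit of $S_0$ has the sign of its residue class. This is the simplest case of the Baer--Krull theorem \cite[\S10.1]{BCR98}. We will combine it with the following.

\begin{lem}\label{L:orderings}
Let $\iota\in L^\times$ satisfy $\iota^*=-\iota$, and let $f\in L_0$ be nonnegative on $\bT^2$ wherever it is defined. Then $f\geq0$ in every ordering of $L_0$ for which $\iota^2<0$.
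\end{lem}

\begin{proof}
The fixed field of the involution on $\bC(z,w)$ is $\bR(x,y)$, with $x$ and $y$ as in Example \ref{E:basic}. These coordinates identify a dense open subset of $\bT^2$ with $\bR^2$. By Artin's solution of Hilbert's seventeenth problem \cite[\S6.1]{BCR98}, $f$ is a sum of squares in $\bR(x,y)$. If $k=\bC$, then $L_0=\bR(x,y)$ and we are done. If $k=\bR$, then $\bR(x,y)$ is the quadratic extension $L_0(i\iota)$. Since $(i\iota)^2=-\iota^2>0$, the given ordering extends to it.
\end{proof}

\section{Unimodular matrices}\label{section: unimodular}

This section is devoted to the following theorem. We prove it in Section \ref{subsection: cancelling}, after carrying out the first two stages described in the introduction.

\begin{thm}\label{T:unimodular}
If $H\in\GL_n(R)$ is positive semidefinite, then $H=A^*A$ for some $A\in\GL_n(R)$.
\end{thm}

The determinant of such an $H$ is a self-adjoint unit that is nonnegative on $\bT^2$, so it is a positive constant. After multiplying $H$ by a positive real number, we are in the following situation.

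\begin{context}\label{context: unimodular}
The matrix $H\in\SL_n(R)$ satisfies $H=H^*$ and is positive definite at every point of $\bT^2$. In particular, $v^*Hv\neq0$ for every nonzero $v\in L^n$.
\end{context}

\subsection{Factorization with denominators in one variable}

\begin{prop}\label{P:generic}
In Context \ref{context: unimodular}, we have $H=G^*G$ for some $G\in\SL_n(K[w^{\pm1}])$.
\end{prop}

\begin{proof}
Write $H=H_-\diag(w^{d_1},\dots,w^{d_n})H_+$ as in Theorem \ref{T:birkhoff}. Taking determinants gives $\sum d_i=0$. Suppose that $d_i<0$ for some $i$, and let $v\in K[w]^n$ be the $i$-th column of $H_+^{-1}$. Then $Hv$ is $w^{d_i}$ times the $i$-th column of $H_-$, and $v^*$ has entries in $K[w^{-1}]$. So $v^*Hv\in w^{-1}K[w^{-1}]$. This element is self-adjoint, so it is zero, which contradicts Context \ref{context: unimodular}. Hence every $d_i$ vanishes.

Let $B=H_+^{-1}$. The hermitian matrix $H_0=B^*HB=B^*H_-$ has entries in $K[w^{-1}]$, and therefore in $K$. It has no isotropic vectors, so the Gram--Schmidt process gives $C\in\GL_n(K)$ with $C^*H_0C=\diag(\rho_1,\dots,\rho_n)$. Each $\rho_i\in K^\times$ is nonnegative on $\bT$ away from its poles. If $s\in k[z]$ is a denominator of $\rho_i$, then Theorem \ref{T:FR} applies to $s^*s\rho_i$. Thus $\rho_i=\psi_i^*\psi_i$ with $\psi_i\in K^\times$, and
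\[
G=\diag(\psi_1,\dots,\psi_n)\,C^{-1}B^{-1}\in\GL_n(K[w^{\pm1}])
\]
satisfies $G^*G=H$. Its determinant $\gamma$ is a unit of $K[w^{\pm1}]$ with $\gamma^*\gamma=1$. Dividing the first row of $G$ by $\gamma$ does not change $G^*G$, and it makes the determinant equal to $1$.
\end{proof}

\subsection{Interpolation by unitary loops}

\begin{prop}\label{P:interpolation}
Let $h\in k[z]$ be a nonconstant polynomial whose complex roots all lie in $\bD^\circ$. For every $\xi\in P/hP$, there is a matrix $V\in\SU_2(P)$ with $V\equiv e_{12}(\xi)\pmod h$.
\end{prop}

\begin{proof}
The classes $\xi$ for which $V$ exists form an additive subgroup of the finite dimensional real vector space $P/hP$. It suffices to show that this subgroup contains a neighborhood of $0$.

Let $d=\deg h$. Let $\cP$ be the real vector space of polynomials in $k[z]$ of degree at most $2d$ with real constant term. Let $\cQ$ be the real vector space of self-adjoint elements of $P$ with exponents in $[-2d,2d]$. The map $\cP\to\cQ$, $a\mapsto a^*a$, has derivative $\dot a\mapsto\dot a+\dot a^*$ at $a=1$, which is an isomorphism. So this map is a local diffeomorphism at $1$.

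For $\eta\in k[z]$ of degree less than $d$, put $b=h^*\eta$. Then $b^*b\in\cQ$. For all small $\eta$ we therefore obtain $a=a_\eta\in\cP$, depending smoothly on $\eta$, such that
\[
a^*a+b^*b=1\qquad\text{and}\qquad a_0=1.
\]
Consider the matrix
\[
V_\eta=\begin{pmatrix}1-2b^*b&2ab\\-2a^*b^*&1-2b^*b\end{pmatrix}.
\]
It lies in $\SU_2(P)$, because its diagonal entries are equal and self-adjoint, and
\[
(1-2b^*b)^2+4(a^*a)(b^*b)=1.
\]
Since $b^*=h\eta^*$ is divisible by $h$, we have $V_\eta\equiv e_{12}(2a_\eta h^*\eta)\pmod h$.

The smooth map $\eta\mapsto 2a_\eta h^*\eta\bmod h$ sends $0$ to $0$, and its derivative there is $\eta\mapsto2h^*\eta\bmod h$. This derivative is an isomorphism. Indeed, the polynomials of degree less than $d$ map isomorphically onto $P/hP$ because $h(0)\neq0$, and $h^*$ is invertible modulo $h$. So the image of the map contains a neighborhood of $0$.
\end{proof}

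\begin{rem}
A large $\xi$ is reached by raising some $V_\eta$ to a large power, so the degree of $V$ depends on the size of $\xi$. This is where the archimedean property of $\bR$ is used. Some dependence of this kind is unavoidable, because the degrees in Theorem \ref{T:intro} cannot be bounded in terms of the degree of $f$ alone \cite{Sch05}.
\end{rem}

\subsection{Cancelling the poles}\label{subsection: cancelling}

The next statement involves no positivity hypothesis. It can be regarded as an Iwasawa decomposition in which the second factor is allowed to have a pole at $z=0$.

\begin{prop}\label{P:cancel}
For every $G\in\SL_n(K[w^{\pm1}])$, there is a matrix $U\in\SU_n(K[w^{\pm1}])$ such that $UG\in\SL_n(\cO[w^{\pm1}])$.
\end{prop}

\begin{proof}
We may assume that $G\neq1$. The ring $K[w^{\pm1}]$ is Euclidean, so $\SL_n(K[w^{\pm1}])$ is generated by elementary matrices. Since $e_{ij}$ is additive, we can write
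\[
G^{-1}=E_1\cdots E_m,\qquad E_l=e_{i_lj_l}(\phi_l\,w^{c_l}),\quad\phi_l\in K,\quad c_l\in\bZ.
\]
Choose a nonconstant $h\in k[z]$, with all of its roots in $\bD^\circ$, such that $h\phi_l\in\cO$ for all $l$. When $k=\bR$ this is possible because the poles of each $\phi_l$ in $\bD^\circ$, counted with multiplicity, are stable under complex conjugation. Let $\beta=h/h^*$. Then $\beta^*\beta=1$ and $\beta\cO=h\cO$, so $\beta\phi_l\in\cO$.

Let $D_l$ be the diagonal matrix with $\beta^{-1}w^{c_l}$ in position $i_l$ and $1$ in the other diagonal positions. It is unitary, and
\[
E_l=D_l\,e_{i_lj_l}(\beta\phi_l)\,D_l^{-1}.
\]
Apply Proposition \ref{P:interpolation} to the polynomial $h^{2m}$ and to an element of $P$ congruent to $\beta\phi_l$ modulo $h^{2m}\cO$. Placing the resulting matrix in rows and columns $i_l,j_l$, we obtain $V_l\in\SU_n(P)$ with
\[
V_l\equiv e_{i_lj_l}(\beta\phi_l)\pmod{h^{2m}\cO}.
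\]
We set $U_l=D_lV_lD_l^{-1}$ and $U=U_1\cdots U_m$. These matrices lie in $\SU_n(K[w^{\pm1}])$.

It remains to count powers of $h$. Write $\cM=\Mat_n(\cO[w^{\pm1}])$. Conjugation by $D_l$ multiplies each entry of a matrix by $1$ or by $(\beta^{-1}w^{c_l})^{\pm1}$, so it maps $\cM$ into $h^{-1}\cM$. Therefore
\[
E_l,\ E_l^{-1},\ U_l\in h^{-1}\cM\qquad\text{and}\qquad U_l-E_l\in h^{2m-1}\cM.
\]
It follows that $G\in h^{-m}\cM$, and that
\[
U-G^{-1}=\sum_{l=1}^mU_1\cdots U_{l-1}\,(U_l-E_l)\,E_{l+1}\cdots E_m\ \in\ h^m\cM.
\]
Hence $UG=1+(U-G^{-1})G$ lies in $\cM$. Its determinant is $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:unimodular}]
We may assume that we are in Context \ref{context: unimodular}. Let $G$ be as in Proposition \ref{P:generic}, let $U$ be as in Proposition \ref{P:cancel}, and set $A=UG$. Then $A^*A=H$ and $\det A=1$. Write $A=\sum_jA_j(z)w^j$, a finite sum with $A_j\in\Mat_n(K)$. We must show that the $A_j$ have no poles in $\bC^\times$.

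By construction they have no poles in $\bD^\circ$. The matrix $A^*=HA^{-1}=H\adj(A)$ also has entries in $\cO[w^{\pm1}]$, so the $A_j^*$ have no poles in $\bD^\circ$. This means that the $A_j$ have no poles with $1<|z|<\infty$. Finally, $\sum_j\tr(A_j^*A_j)$ is the coefficient of $w^0$ in $\tr H$, which lies in $P$. On $\bT$, this sum is the sum of the squared absolute values of all entries of all the $A_j$. So these entries are bounded on $\bT$, and they have no poles there.
\end{proof}

\section{The factorization theorem}

\begin{thm}\label{T:square}
Let $F\in\Mat_n(R)$ be positive semidefinite, and suppose that $\det F=q^*q$ for a nonzero $q\in R$. Then $F=A^*A$ for some $A\in\Mat_n(R)$ with $\det A=q$.
\end{thm}

We will prove this in Section \ref{subsection: enlarging}, by induction on the number of prime factors of $q$. The inductive step takes place in the following setting.

\begin{context}\label{context: prime}
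The matrix $H\in\Mat_n(R)$ is positive semidefinite with $\det H\neq0$, and $\varpi\in R$ is an irreducible element such that $\varpi^*\varpi$ divides $\det H$. For $v,v'\in L^n$ we write $\langle v,v'\rangle=v^*Hv'$.
\end{context}

\subsection{Isotropic vectors along a curve}

\begin{lem}\label{L:isotropic}
In Context \ref{context: prime}, there is a vector $v\in R^n$ such that
\begin{equation}\label{E:isotropic}
v\notin\varpi R^n,\qquad Hv\in\varpi R^n,\qquad\langle v,v\rangle\in\varpi^*\varpi R.
\end{equation}
\end{lem}

\begin{proof}
Let $\fp=\varpi R$. There are two cases.

\medskip
\noindent\textit{Case 1: $\fp^*\neq\fp$.}
\medskip

The matrix $H$ has determinant zero over the domain $R/\fp$, so some $v\in R^n$ satisfies the first two conditions. The element $\langle v,v\rangle$ is self-adjoint and divisible by $\varpi$. It is therefore divisible by $\varpi^*$, which is prime to $\varpi$, and the third condition follows.

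\medskip
\noindent\textit{Case 2: $\fp^*=\fp$.}
\medskip

The involution acts on the discrete valuation ring $S=R_\fp$. The elements $z-z^{-1}$ and $w-w^{-1}$ have no common factor, so one of them, which we call $\iota$, is a unit of $S$. We have $\iota^*=-\iota$, and hence $S=S_0\oplus S_0\iota$, where $S_0=S\cap L_0$. In the expression
\[
\varpi=\frac{\varpi+\varpi^*}{2}+\frac{\varpi-\varpi^*}{2\iota}\,\iota,
\]
both fractions lie in $S_0\cap\varpi S$, so one of them is a uniformizer $t$ of $S$. Thus $S_0$ is a discrete valuation ring of $L_0$ with uniformizer $t$. If $\kappa_0$ is its residue field, then $S/tS=\kappa_0\oplus\kappa_0\bar\iota$. In particular, $\kappa_0$ is finitely generated of transcendence degree $1$ over $\bR$.

We claim that $S^n$ has an orthogonal basis. If $c=\langle v,v'\rangle$, then
\begin{align*}
c+c^*&=\langle v+v',v+v'\rangle-\langle v,v\rangle-\langle v',v'\rangle,\\
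\iota(c-c^*)&=\langle v+\iota v',v+\iota v'\rangle-\langle v,v\rangle-\langle\iota v',\iota v'\rangle.
\end{align*}
Since $2$ and $\iota$ are units, the least valuation of a value of the form on $S^n$ is attained by some $\langle v_1,v_1\rangle$. Then $S^n=Sv_1\oplus v_1^\perp$, and the claim follows by induction on $n$.

Let $v_1,\dots,v_n$ be an orthogonal basis, and write $\langle v_i,v_i\rangle=u_it^{e_i}$ with $u_i\in S_0^\times$ and $e_i\geq0$. The sum of the $e_i$ is the valuation of $\det H$, so it is at least $2$. It is enough to find $v\in S^n\setminus tS^n$ with
\begin{equation}\label{E:local}
\langle v_i,v\rangle\in tS\ \text{ for all } i\qquad\text{and}\qquad\langle v,v\rangle\in t^2S,
\end{equation}
because a multiple of $v$ by a suitable element of $R\setminus\fp$ then satisfies \eqref{E:isotropic}. If $e_i\geq2$ for some $i$, we take $v=v_i$. Otherwise we may assume that $e_1=e_2=1$.

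In this situation, $\bar\iota^{\,2}$ is positive in every ordering of $\kappa_0$. If it were negative in some ordering, then the Baer--Krull construction would give an ordering of $L_0$ in which $\iota^2<0$ and $u_1t<0$. This contradicts Lemma \ref{L:orderings}, because $u_1t=v_1^*Hv_1$ is nonnegative on $\bT^2$. So the quadratic form
\[
\bar u_1\,(X_1^2-\bar\iota^{\,2}Y_1^2)+\bar u_2\,(X_2^2-\bar\iota^{\,2}Y_2^2)
\]
over $\kappa_0$ is indefinite for every ordering, and it has a nontrivial zero by Theorem \ref{T:witt}. Lift the coordinates of this zero to $S_0$, and put $c_j=X_j+Y_j\iota$ for $j=1,2$. Then $c_1$ and $c_2$ are not both in $tS$, and $u_1c_1^*c_1+u_2c_2^*c_2\in tS$. The vector $v=c_1v_1+c_2v_2$ satisfies \eqref{E:local}.
\end{proof}

\subsection{Enlarging the lattice}\label{subsection: enlarging}

\begin{prop}\label{P:split_prime}
In Context \ref{context: prime}, we have $H=T^*H'T$, where $T,H'\in\Mat_n(R)$, the matrix $H'$ is positive semidefinite, and $\det T=\varpi$.
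\end{prop}

\begin{proof}
Let $v$ be as in Lemma \ref{L:isotropic}, and let $N=R^n+R\,\varpi^{-1}v\subset L^n$. By \eqref{E:isotropic}, the form takes values in $R$ on $N$. Let $M=\bigcap_\fp N_\fp$ be the double dual of $N$, where $\fp$ runs over all primes of height one. It is free of rank $n$.

The form takes values in $R$ on $M$ as well. To see this, fix $m,m'\in M$ and a prime $\fp$ of height one. There are $s\in R\setminus\fp^*$ and $s'\in R\setminus\fp$ with $sm,s'm'\in N$. Then $s^*s'\langle m,m'\rangle\in R$ and $s^*s'\notin\fp$, so $\langle m,m'\rangle\in R_\fp$. This holds for every $\fp$, and $\bigcap_\fp R_\fp=R$.

Choose a basis of $M$. Let $H'$ be its Gram matrix, and let $T$ be the matrix of the inclusion $R^n\subset M$. Then $H=T^*H'T$. The valuation of $\det T$ at $\fp$ is the length of $M_\fp/R_\fp^n=N_\fp/R_\fp^n$. This length is $1$ for $\fp=\varpi R$, because $v\notin\varpi R^n$, and it is $0$ for every other $\fp$. So $\det T$ is a unit times $\varpi$, and after rescaling one basis vector we have $\det T=\varpi$. Finally, $H'$ is positive semidefinite at the points of $\bT^2$ where $\varpi\neq0$, and hence on all of $\bT^2$.
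\end{proof}

\begin{proof}[Proof of Theorem \ref{T:square}]
Suppose first that $q$ is a unit. By Theorem \ref{T:unimodular}, we have $F=A^*A$ with $A\in\GL_n(R)$. The unit $u=q/\det A$ satisfies $u^*u=1$, and multiplying the first row of $A$ by $u$ gives the required matrix.

Otherwise, write $q=\varpi q'$ with $\varpi$ irreducible. Proposition \ref{P:split_prime} gives $F=T^*F'T$, where $F'$ is positive semidefinite, $\det T=\varpi$, and hence $\det F'=q'^*q'$. By induction, $F'=A'^*A'$ with $\det A'=q'$. We take $A=A'T$.
\end{proof}

\subsection{The least number of rows}

\begin{thm}\label{T:main}
Let $F\in\Mat_n(R)$ be positive semidefinite of rank $r\geq1$ over $L$. Then $F$ has a nonzero principal $r\times r$ minor. If $\delta$ is any such minor, then the following hold.
\begin{enumerate}
\item There is an $(r+1)\times n$ matrix $A$ over $R$ with $F=A^*A$.
\item There is an $r\times n$ matrix $A$ over $R$ with $F=A^*A$ if and only if $\delta=q^*q$ for some $q\in R$.
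\end{enumerate}
In both cases, $A$ can be chosen with entries in $k[z,w]$.
\end{thm}

\begin{proof}
The last assertion follows on multiplying $A$ by a monomial. For the others, we first reduce to a nonsingular matrix. The row vectors over $R$ that vanish on $\ker F\subset R^n$ form the module $\Hom_R(R^n/\ker F,R)$, which is free of rank $r$. Let $B$ be an $r\times n$ matrix whose rows are a basis of it. Then $F=CB$ for a matrix $C$ over $R$, and so $F=B^*C^*$. Because $B^*$ is injective, $C^*$ vanishes on $\ker F$. Hence $C^*=F'B$ with $F'\in\Mat_r(R)$, and
\[
F=B^*F'B.
\]
As $B$ has a right inverse over $L$, the matrix $F'$ is positive semidefinite, and $f=\det F'$ is nonzero. The principal $r\times r$ minors of $F$ are the elements $b^*bf$, where $b$ runs over the maximal minors of $B$. In particular, one of them is nonzero.

\medskip
\noindent\textit{Proof of (1):}
\medskip

The block diagonal matrix $F'\oplus(f)$ is positive semidefinite, and its determinant is $f^2=f^*f$. By Theorem \ref{T:square}, it equals $\tilde A^*\tilde A$ for some $\tilde A\in\Mat_{r+1}(R)$. The first $r$ columns of $\tilde A$ form a matrix $A'$ with $F'=A'^*A'$, and we take $A=A'B$.

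\medskip
\noindent\textit{Proof of (2):}
\medskip

If $F=A^*A$ and $A$ has $r$ rows, then $\delta=q^*q$, where $q$ is the corresponding maximal minor of $A$. Conversely, suppose that $\delta=b^*bf$ equals $q^*q$. Then $f=c^*c$ with $c=q/b\in L$, and we claim that $c$ can be replaced by an element of $R$. Suppose that an irreducible $\varpi$ occurs in $c$ with exponent $-e<0$. Since $c^*c\in R$, the element $\varpi^*$ is not associate to $\varpi$, and it occurs in $c$ with exponent at least $e$. Multiplying $c$ by $(\varpi/\varpi^*)^e$ preserves $c^*c$, and it removes $\varpi$ from the denominator without introducing a new denominator. After finitely many steps we have $c\in R$. Theorem \ref{T:square} now gives $F'=A'^*A'$ with $A'$ square, and again we take $A=A'B$.
\end{proof}

Theorem \ref{T:intro} is the case $k=\bC$ of part (1), after adding zero rows if necessary. Part (2), applied to $\diag(f,1,\dots,1)$ with $f$ as in Example \ref{E:basic}, shows that $n+1$ rows are needed for every $n$.

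\section{Applications}

\subsection{Sums of squares on the torus and on the square}

The \emph{Pythagoras number} of a ring is the least $p$ such that every sum of squares in the ring is a sum of $p$ squares. Let
\[
\bR[\bT^2]=\bR[x_1,y_1,x_2,y_2]/(x_1^2+y_1^2-1,\ x_2^2+y_2^2-1).
\]
Setting $z=x_1+iy_1$ and $w=x_2+iy_2$ identifies it with the ring of self-adjoint elements of $\bC[z^{\pm1},w^{\pm1}]$.

\begin{cor}\label{C:pythagoras}
Every nonnegative element of $\bR[\bT^2]$ is a sum of four squares, and the Pythagoras number of $\bR[\bT^2]$ is $4$.
\end{cor}

\begin{proof}
For the first statement, separate $a$ and $b$ in Theorem \ref{T:intro} into real and imaginary parts. The fraction field of $\bR[\bT^2]$ is $\bR(x,y)$, in which Motzkin's polynomial is not a sum of three squares \cite{CEP71}. The function $g$ of Example \ref{E:basic} is the product of this polynomial with a nonzero square, so it is not a sum of three squares either.
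\end{proof}

The case $k=\bR$ gives a two-variable form of the Markov--Luk\'acs theorem.

\begin{cor}
If $f\in\bR[X,Y]$ is nonnegative on $[-1,1]^2$, then
\[
f=\sigma_0+(1-X^2)\,\sigma_1+(1-Y^2)\,\sigma_2+(1-X^2)(1-Y^2)\,\sigma_3,
\]
where each $\sigma_i$ is a sum of two squares in $\bR[X,Y]$.
\end{cor}

\begin{proof}
Take $k=\bR$, and put $X=\frac12(z+z^{-1})$, $Y=\frac12(w+w^{-1})$, $s=\frac12(z-z^{-1})$ and $s'=\frac12(w-w^{-1})$. Then $R$ is free over $\bR[X,Y]$ with basis $1,s,s',ss'$. If $a=a_0+a_1s+a_2s'+a_3ss'$, then the coefficient of $1$ in $a^*a$ is
\[
a_0^2+(1-X^2)a_1^2+(1-Y^2)a_2^2+(1-X^2)(1-Y^2)a_3^2.
\]
Write $f=a^*a+b^*b$ using Theorem \ref{T:main}, and compare the coefficients of $1$.
\end{proof}

\subsection{Projections and unitary extension}

\begin{cor}\label{C:extension}
\quad
\begin{enumerate}
\item If $\Pi\in\Mat_n(R)$ satisfies $\Pi=\Pi^*=\Pi^2$ and has rank $l$, then $\Pi=WW^*$ for an $n\times l$ matrix $W$ over $R$ with $W^*W=1$.
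\item Every $n\times l$ matrix $V$ over $R$ with $V^*V=1$ consists of the first $l$ columns of a unitary matrix in $\Mat_n(R)$.
\end{enumerate}
\end{cor}

\begin{proof}
The image and the kernel of $\Pi$ are complementary orthogonal submodules of $R^n$, and they are free by Theorem \ref{T:free}. Let the columns of $B_1$ and $B_2$ be bases of them. The matrix $B=(B_1\,|\,B_2)$ is invertible over $R$, and $B^*B=(B_1^*B_1)\oplus(B_2^*B_2)$. So $B_1^*B_1\in\GL_l(R)$, and Theorem \ref{T:unimodular} gives $B_1^*B_1=A^*A$ with $A\in\GL_l(R)$. The columns of $W=B_1A^{-1}$ are an orthonormal basis of the image of $\Pi$, which proves (1).

For (2), apply (1) to $\Pi=1-VV^*$. The matrix $(V\,|\,W)$ is then unitary.
\end{proof}

\begin{rem}
In the language of lattice models, part (1) says that the image of a translation invariant projection of finite range on $\ell^2(\bZ^2)^n$ has an orthonormal basis of compactly supported Wannier functions. The corresponding statement on $\bZ$ is proved in \cite{SHR21}.
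\end{rem}

\subsection{Wavelets and tight frames on the plane}

Fix a dilation matrix, that is, a matrix $\Lambda\in\Mat_2(\bZ)$ whose eigenvalues have absolute value greater than $1$. Let $m=|\det\Lambda|$, and let $\gamma_1,\dots,\gamma_m$ represent the classes of $\bZ^2/\Lambda\bZ^2$. For $\varphi\in L^2(\bR^2)$, we put $\varphi_j(x)=\sqrt m\,\varphi(\Lambda x-\gamma_j)$. If $\varphi$ satisfies a finite refinement equation
\begin{equation}\label{E:refinement}
\varphi(x)=\sum_{j=1}^m\sum_{\nu\in\bZ^2}c_{j,\nu}\,\varphi_j(x-\nu),\qquad c_{j,\nu}\in k,
\end{equation}
then the associated \emph{polyphase vector} $v\in R^m$ has entries $v_j=\sum_\nu c_{j,\nu}z^{\nu_1}w^{\nu_2}$.

Recall that a multiresolution analysis with orthonormal scaling function $\varphi$ is an increasing sequence of closed subspaces $(\mathcal V_i)_{i\in\bZ}$ of $L^2(\bR^2)$, with dense union and zero intersection, such that $\mathcal V_{i+1}=\{f\circ\Lambda : f\in\mathcal V_i\}$ and the integer translates of $\varphi$ form an orthonormal basis of $\mathcal V_0$.

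\begin{cor}\label{C:wavelets}
Let $\varphi$ be a compactly supported $k$-valued orthonormal scaling function of a multiresolution analysis. Then there are finite $k$-linear combinations $\psi_1,\dots,\psi_{m-1}$ of the functions $\varphi(\Lambda x-\nu)$, $\nu\in\bZ^2$, such that the functions
\[
m^{i/2}\psi_l(\Lambda^ix-\nu),\qquad i\in\bZ,\quad\nu\in\bZ^2,\quad1\leq l\leq m-1,
\]
form an orthonormal basis of $L^2(\bR^2)$.
\end{cor}

\begin{proof}
The integer translates of $\varphi_1,\dots,\varphi_m$ form an orthonormal basis of $\mathcal V_1$. This identifies $\mathcal V_1$ with $L^2(\bT^2)^m$, in such a way that translations become multiplication by monomials. Since $\varphi$ has compact support, it has nonzero inner product with only finitely many of these basis vectors. So \eqref{E:refinement} holds, and $\varphi$ corresponds to the polyphase vector $v\in R^m$. Orthonormality of the translates of $\varphi$ means that $v^*v=1$.

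Complete $v$ to a unitary matrix by Corollary \ref{C:extension}, and let $\psi_1,\dots,\psi_{m-1}\in\mathcal V_1$ correspond to the other columns. Their integer translates form an orthonormal basis of the orthogonal complement of $\mathcal V_0$ in $\mathcal V_1$. The space $L^2(\bR^2)$ is the orthogonal direct sum of the dilates of this complement.
\end{proof}

For refinable functions whose translates are not orthonormal, such as box splines, the unitary extension principle of Ron and Shen \cite{RS97} constructs tight wavelet frames from solutions $Q$ of the equation
\begin{equation}\label{E:UEP}
vv^*+QQ^*=1.
\end{equation}
Each column of $Q$ gives one compactly supported generator of the frame. A necessary condition for \eqref{E:UEP} is that $v^*v\leq1$ on $\bT^2$, and it is shown in \cite{CPSS13} that in two variables this condition is sufficient if the number of columns is unrestricted. We can determine that number.

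\begin{cor}\label{C:frames}
Let $v\in R^m$ satisfy $v^*v\leq1$ on $\bT^2$. The least number of columns of a matrix $Q$ over $R$ that satisfies \eqref{E:UEP} is $m-1$ if $v^*v=1$, it is $m$ if $1-v^*v=q^*q$ for a nonzero $q\in R$, and it is $m+1$ in all other cases.
\end{cor}

\begin{proof}
The matrix $F=1-vv^*$ is positive semidefinite, with determinant $1-v^*v$. If $v^*v=1$, then $F$ is a projection of rank $m-1$, and we apply Corollary \ref{C:extension}. Otherwise $F$ has rank $m$, and we apply Theorem \ref{T:main} and take $Q=A^*$.
\end{proof}

\begin{thebibliography}{CDLR82}

\bibitem[Bas00]{Bas00}
S.~Basu, \emph{A constructive algorithm for 2-D spectral factorization with rational spectral factors}, IEEE Trans. Circuits Systems I \textbf{47} (2000), 1309--1318.

\bibitem[BCR98]{BCR98}
J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[BK23]{BK23}
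K.~B{\l}achut and T.~Kowalczyk, \emph{Sums of squares on hypersurfaces}, arXiv:2308.00095.

\bibitem[Bou72]{Bou72}
N.~Bourbaki, \emph{Commutative algebra}, Hermann, 1972.

\bibitem[BPSV19]{BPSV19}
G.~Blekherman, D.~Plaumann, R.~Sinn and C.~Vinzant, \emph{Low-rank sum-of-squares representations on varieties of minimal degree}, Int. Math. Res. Not. (2019), 33--54.

\bibitem[CDLR82]{CDLR82}
M.~D.~Choi, Z.~D.~Dai, T.~Y.~Lam and B.~Reznick, \emph{The Pythagoras number of some affine algebras and local algebras}, J. Reine Angew. Math. \textbf{336} (1982), 45--82.

\bibitem[CEP71]{CEP71}
J.~W.~S.~Cassels, W.~J.~Ellison and A.~Pfister, \emph{On sums of squares and on elliptic curves over function fields}, J. Number Theory \textbf{3} (1971), 125--149.

\bibitem[CP52]{CP52}
A.~Calder\'on and R.~Pepinsky, \emph{On the phases of Fourier coefficients for positive real periodic functions}, in: Computing methods and the phase problem in X-ray crystal analysis, Pennsylvania State College, 1952, 339--348.

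\bibitem[CPSS13]{CPSS13}
M.~Charina, M.~Putinar, C.~Scheiderer and J.~St\"ockler, \emph{An algebraic perspective on multivariate tight wavelet frames}, Constr. Approx. \textbf{38} (2013), 253--276.

\bibitem[CTS79]{CTS79}
J.-L.~Colliot-Th\'el\`ene and J.-J.~Sansuc, \emph{Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. \textbf{244} (1979), 105--134.

\bibitem[Dri04]{Dri04}
M.~A.~Dritschel, \emph{On factorization of trigonometric polynomials}, Integral Equations Operator Theory \textbf{49} (2004), 11--42.

\bibitem[Dri25]{Dri25}
M.~A.~Dritschel, \emph{Factoring non-negative operator valued trigonometric polynomials in two variables}, Math. Ann. \textbf{391} (2025).

\bibitem[Fej16]{Fej16}
L.~Fej\'er, \emph{\"Uber trigonometrische Polynome}, J. Reine Angew. Math. \textbf{146} (1916), 53--82.

\bibitem[GW04]{GW04}
J.~S.~Geronimo and H.~J.~Woerdeman, \emph{Positive extensions, Fej\'er--Riesz factorization and autoregressive filters in two variables}, Ann. of Math. \textbf{160} (2004), 839--906.

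\bibitem[HLT23]{HLT23}
Y.~Hu, J.~Liu and Y.~Tian, \emph{Strong approximation and Hasse principle for integral quadratic forms over affine curves}, arXiv:2312.08849.

\bibitem[HM82]{HM82}
M.~Hazewinkel and C.~F.~Martin, \emph{A short elementary proof of Grothendieck's theorem on algebraic vectorbundles over the projective line}, J. Pure Appl. Algebra \textbf{25} (1982), 207--211.

\bibitem[HS19]{HS19}
C.~Hanselka and R.~Sinn, \emph{Positive semidefinite univariate matrix polynomials}, Math. Z. \textbf{292} (2019), 83--101.

\bibitem[Kne66]{Kne66}
M.~Kneser, \emph{Strong approximation}, in: Algebraic groups and discontinuous subgroups, Proc. Sympos. Pure Math. \textbf{9}, Amer. Math. Soc., 1966, 187--196.

\bibitem[KPS16]{KPS16}
A.~Krivoshein, V.~Protasov and M.~Skopina, \emph{Multivariate wavelet frames}, Springer, 2016.

\bibitem[Kum90]{Kum90}
A.~Kummert, \emph{Spectral factorization of two-variable para-Hermitian polynomial matrices}, Multidimens. Systems Signal Process. \textbf{1} (1990), 327--339.

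\bibitem[LLS96]{LLS96}
W.~Lawton, S.~L.~Lee and Z.~Shen, \emph{An algorithm for matrix extension and wavelet construction}, Math. Comp. \textbf{65} (1996), 723--737.

\bibitem[MLK77]{MLK77}
M.~Morf, B.~C.~L\'evy and S.-Y.~Kung, \emph{New results in 2-D systems theory, part I: 2-D polynomial matrices, factorization, and coprimeness}, Proc. IEEE \textbf{65} (1977), 861--872.

\bibitem[Par78]{Par78}
R.~Parimala, \emph{Failure of a quadratic analogue of Serre's conjecture}, Amer. J. Math. \textbf{100} (1978), 913--924.

\bibitem[Pfi67]{Pfi67}
A.~Pfister, \emph{Zur Darstellung definiter Funktionen als Summe von Quadraten}, Invent. Math. \textbf{4} (1967), 229--237.

\bibitem[Ros68]{Ros68}
M.~Rosenblum, \emph{Vectorial Toeplitz operators and the Fej\'er--Riesz theorem}, J. Math. Anal. Appl. \textbf{23} (1968), 139--147.

\bibitem[RS97]{RS97}
A.~Ron and Z.~Shen, \emph{Affine systems in $L_2(\mathbb R^d)$: the analysis of the analysis operator}, J. Funct. Anal. \textbf{148} (1997), 408--447.

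\bibitem[Rud63]{Rud63}
W.~Rudin, \emph{The extension problem for positive-definite functions}, Illinois J. Math. \textbf{7} (1963), 532--539.

\bibitem[Sch00]{Sch00}
C.~Scheiderer, \emph{Sums of squares of regular functions on real algebraic varieties}, Trans. Amer. Math. Soc. \textbf{352} (2000), 1039--1069.

\bibitem[Sch05]{Sch05}
C.~Scheiderer, \emph{Non-existence of degree bounds for weighted sums of squares representations}, J. Complexity \textbf{21} (2005), 823--844.

\bibitem[Sch06]{Sch06}
C.~Scheiderer, \emph{Sums of squares on real algebraic surfaces}, Manuscripta Math. \textbf{119} (2006), 395--410.

\bibitem[Ses58]{Ses58}
C.~S.~Seshadri, \emph{Triviality of vector bundles over the affine space $K^2$}, Proc. Nat. Acad. Sci. U.S.A. \textbf{44} (1958), 456--458.

\bibitem[SHR21]{SHR21}
P.~Sathe, F.~Harper and R.~Roy, \emph{Compactly supported Wannier functions and strictly local projectors}, J. Phys. A \textbf{54} (2021), 335302.

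\bibitem[Swa78]{Swa78}
R.~G.~Swan, \emph{Projective modules over Laurent polynomial rings}, Trans. Amer. Math. Soc. \textbf{237} (1978), 111--120.

\bibitem[Wit37]{Wit37}
E.~Witt, \emph{Theorie der quadratischen Formen in beliebigen K\"orpern}, J. Reine Angew. Math. \textbf{176} (1937), 31--44.

\end{thebibliography}

\end{document}
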